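\documentclass[12pt]{amsproc}
\usepackage{amssymb}

\newtheorem*{mtheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{mntheorem}[theorem]{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rank}{rank}
\def\RR{{\mathbb R}}
\def\FF{{\mathbb F}}
\def\LL{{\mathcal L}}
\def\EE{{\mathcal E}}
\def\ZZ{{\mathcal Z}}
\def\JJ{{\mathcal J}}
\def\mm{{\mathfrak m}}
\def\ph{\varphi}

\begin{document}

\title[Flags and Faces of Polytopes]{Flags and Faces of Polytopes\\ of Dimension at most Seven}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
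B\'ar\'any asked whether the number of complete flags of a convex $d$-polytope is at most a constant, depending only on~$d$, times its number of faces. For $d\le 4$, this follows from Euler's formula. We prove it for all $d\le 7$, and we determine which single face numbers bound the number of flags in these dimensions. The main step is a linear bound for families of discs in $\RR^4$, obtained from a rank estimate in characteristic two. As a consequence, every polytope of dimension at least seven has a four-dimensional face from a fixed finite list, and seven is best possible. For $d\ge 8$, the question remains open.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\noindent For a simplicial $d$-polytope\footnote{All polytopes are convex. For their basic theory, see \cite{Zi}.}~$P$, counting flags is the same as counting facets, since each facet lies in exactly $d!$ complete flags. Let $\ph(P)$ denote the number of complete flags, $f_k(P)$ the number of $k$-dimensional faces, and $f(P)$ the total number of faces. We thus have an inequality
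$$
\ph(P)\;\le\; c_d\, f(P) \leqno{(*)}
$$
for simplicial polytopes and, by duality, for simple ones. In the simple case, a theorem of Nikulin \cite{Ni} says more: for $k\le\lceil d/2\rceil$, the average size of a $k$-face is bounded in terms of~$d$.

For a general polytope, a face may at the same time have many faces and lie in many faces. It is then unclear why the flags should not vastly outnumber the faces. B\'ar\'any asked whether $(*)$ holds for all $d$-polytopes (see \cite{Ka2}). For $d\le 4$, it does, by the planarity of vertex figures. The closest earlier work that we know is that of Bondarenko and Poliakova \cite{BoPo}. They prove $\ph(P)=O(f(P)^{4/3})$ for $d=5$, using the Szemer\'edi--Trotter theorem. For arbitrary~$d$, they prove a bound with exponent~$4$ and state that their method can be modified to give exponent~$2$.

The general form of Nikulin's theorem is a related problem. Kalai \cite{Ka1} conjectured that every polytope of sufficiently high dimension has a $k$-face which is a simplex or a cube. A weaker form asks for a $k$-face from some finite list of combinatorial types. For $k=3$, Meisinger, Kleinschmidt, and Kalai \cite{MKK} proved this for rational polytopes of dimension at least~$9$; see \cite{DFGLZ} for recent progress and for the case of simple polytopes. Our result bears on both problems.

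\begin{mtheorem}
There is a constant $c$ such that every polytope $P$ of dimension $d$, where $2\le d\le 7$, satisfies
$$
\ph(P)\;\le\; c\, f_k(P)\qquad\text{for}\quad \lfloor d/2\rfloor-1\le k\le\lceil d/2\rceil .
$$
In particular, B\'ar\'any's inequality $(*)$ holds for $d\le 7$.
\end{mtheorem}

The range of $k$ cannot be enlarged. The case $d=7$, $k=4$ settles the finite list problem for four-dimensional faces, with the optimal dimension. We do not obtain an explicit value of~$c$, and we do not decide $(*)$ for $d\ge 8$.

The proof examines a hypothetical sequence of counterexamples. Outside a negligible set of flags, every face is then {\it large}, meaning that it has many faces, or {\it crowded}, meaning that it lies in many faces. In the boundary of a five-dimensional face figure, the crowded faces form a comparatively small subcomplex. Intersection numbers in $\RR^4$ show that this subcomplex rarely meets a facet in a short unfilled cycle. Convexity shows that it meets the facets in essentially planar complexes, and this controls the long cycles as well. Dual statements hold for the large faces. Together, they leave too few large and crowded faces to fill a seven-dimensional polytope.

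Section~0 contains notation and two elementary lemmas. In section~1, we use combinatorial intersection cohomology to compare $f(P)$ with the middle face numbers. The estimate for discs in $\RR^4$ is proved in section~2. In section~3, we introduce large and crowded faces, treat dimension five, and reduce the Main Theorem to two propositions. These are proved in sections~5 and~6, by means of the description of crowded faces in section~4. The last section is devoted to unavoidable faces and to sharpness.

\setcounter{section}{-1}
\section{Preliminaries}

\noindent The faces of a $d$-polytope $P$ include $\emptyset$ and $P$. The {\it rank\/} of a face is $\rk J:=\dim J+1$, and we put $r:=d+1$. We write $J\vee K$ for the smallest face containing $J$ and~$K$. For $J\subset K$, the interval $[J,K]$ is the face lattice of a polytope $K/J$. We identify the faces of $K/J$ with the elements of $[J,K]$, and we denote by $\ph(J,K)$ the number of maximal chains of that interval. With
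$$
a(J):=\ph(\emptyset,J),\qquad b(J):=\ph(J,P),
$$
exactly $a(J)\,b(J)$ flags pass through~$J$. A {\it chain\/} consists of non-empty proper faces of~$P$. There are at most $\ph(P)$ chains with prescribed ranks.

We use two standard facts. First, the vertices outside a proper face induce a connected subgraph of the graph of a polytope; dually, the facets missing a given vertex are connected through ridges. Second, the barycentric subdivision of $\partial P$ arises by stellar subdivisions, so it is isomorphic to the boundary of a simplicial polytope. For $d=5$, a Schlegel diagram therefore embeds its $2$-skeleton linearly in~$\RR^4$.

\begin{lemma}\label{planar}
Let $S$ be a set of vertices of a $3$-polytope. There are at most $18|S|$ pairs $(x,Y)$ such that $x\in S$ and $Y$ is an edge or a facet containing both $x$ and another vertex of~$S$.
\end{lemma}

\begin{proof}
In each facet, join cyclically consecutive vertices from $S$ by segments. This gives a simple planar graph on~$S$, which has at most $3|S|$ edges. For each pair $(x,Y)$, some segment in $Y$ ends at~$x$. A segment has two ends and lies in at most three proper faces.
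\end{proof}

The next lemma describes shadow boundaries of facets. Their use in counting faces goes back to Perles and Shephard \cite{PeSh}; see also \cite{Hi}.

\begin{lemma}\label{shadow}
Let $\Pi$ be a $5$-polytope. One can assign to each facet $H$ a subcomplex $\Sigma_H$ of $\partial H$, either empty or isomorphic to the boundary complex of a $3$-polytope, such that each non-empty face $J$ belongs to $\Sigma_H$ for all but at most two facets $H\supset J$.
\end{lemma}

\begin{proof}
Choose a linear function $\lambda$ that separates the vertices of the polar polytope~$\Pi^*$. Let $\Sigma_H$ consist of the non-empty faces $J\subset H$ such that the vertex $H^*$ is neither the maximum nor the minimum of $\lambda$ on the dual face~$J^*$. The last assertion is then clear. The level hyperplane of $\lambda$ through $H^*$ avoids the vertices of the four-dimensional vertex figure at~$H^*$. It either misses that figure or cuts it in a $3$-polytope~$D$. In the latter case, the non-empty proper faces of $D$ correspond to the $J^*$ with $J\in\Sigma_H$, so $\Sigma_H$ is isomorphic to the boundary complex of~$D^*$.
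\end{proof}

\section{Face Numbers and Minimal Extension Sheaves}

\noindent In this section, $d$ is arbitrary. Let $\sigma\subset V:=\RR^r$ be the cone over~$P$, so that faces of rank $j$ become cones of dimension~$j$. We give the algebra $A$ of polynomial functions on $V$ its usual grading and put $\mm:=A^{>0}$. We fix a simplicial subdivision of~$\sigma$, to which the words ``piecewise polynomial'' refer.

Let $\LL$ be the minimal extension sheaf on the fan of faces of~$\sigma$. Such sheaves were introduced in \cite{BBFK1} and studied for arbitrary real fans in \cite{BBFK2} and \cite{BrLu}. We write $\LL(F,\partial F)$ for the module of sections over a face $F$ that vanish on its boundary. We need the following results.
\begin{enumerate}
\item[(D)] {\it Decomposition\/} \cite{BBFK2}: The sheaf $\LL$ of graded $A$-modules is flabby. It is a direct summand of the sheaf of continuous piecewise polynomial functions.
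\item[(P)] {\it Poincar\'e duality\/} \cite{BBFK2}: For a face $F$ of rank~$j$, the quotient of $\LL(F,\partial F)$ modulo $\mm$ is one-dimensional in degree~$j$. The same holds for the module of piecewise polynomial functions on $F$ that vanish on~$\partial F$.
\item[(V)] {\it Vanishing}, a consequence of the hard Lefschetz theorem \cite{Kar}: The module $\LL(\sigma)$ is generated in degrees less than~$r/2$.
\end{enumerate}
The following argument is a combinatorial counterpart of the lifting of algebraic cycles to intersection homology \cite{BBFGK}. It uses Brion's integration formula \cite{Bri}.

\begin{proposition}\label{down}
For $r/2\le j\le r$, we have $f_{j-1}(P)\le rj\,f_{j-2}(P)$.
\end{proposition}

\begin{proof}
Choose a linear map $p=(p_1,\dots,p_j)\colon V\to\RR^j$ that is injective on the span of each face $F$ of rank~$j$, and use it to identify these spans with~$\RR^j$. For a piecewise polynomial function~$s$, put
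$$
\int_F s:=\sum_\rho \frac{s_\rho}{\psi_\rho}\;\in\;\RR(p_1,\dots,p_j).
$$
Here $\rho$ runs through the $j$-dimensional cones of the subdivision lying in~$F$, and $s_\rho$ is the polynomial that agrees with $s$ on~$\rho$. The denominator $\psi_\rho$ is the product of $j$ linear forms, of determinant $\pm1$, whose non-negativity defines $p(\rho)$.

Call a family $(w_F)$ of real numbers {\it balanced\/} if, for each face $E$ of rank $j-1$, the faces $F\supset E$ projecting to the two sides of $p(E)$ have the same total weight. The term $s_\rho/\psi_\rho$ has at most simple poles, along the facets $\eta$ of~$\rho$. Its residue there depends only on $\eta$ and $s|_\eta$, up to a sign that records the side on which $p(\rho)$ lies. Hence $\sum_F w_F\int_F s$ is a polynomial if $w$ is balanced. It then vanishes for $s$ homogeneous of degree $j-1$.

For the same reason, $\int_F$ takes polynomial values on functions vanishing on~$\partial F$. It is $A$-linear, lowers degrees by~$j$, and sends $\psi_\rho$, extended by zero, to~$1$. By (D) and~(P), there is thus a section $s^F\in\LL(F,\partial F)$ of degree $j$ with $\int_F s^F=1$. We extend it by zero to the other faces of rank~$j$ and then, by flabbiness, to~$\sigma$.

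Let $\ell$ run through a basis of $V^*$, and write $\ell|_F=\sum_i\ell_{F,i}\,p_i$. Suppose that all $rj$ families $(w_F\ell_{F,i})_F$ are balanced. This imposes at most $rj\,f_{j-2}(P)$ linear conditions on~$w$. For a face $G$ of rank~$j$, property (V) gives $s^G=\sum_\ell \ell\, s_\ell$ with sections $s_\ell$ of degree $j-1$. Therefore,
$$
w_G=\sum_F w_F\int_F s^G=\sum_{\ell,i}p_i\sum_F w_F\,\ell_{F,i}\int_F s_\ell=0 .
$$
The conditions thus force $w=0$, which proves the inequality.
\end{proof}

Applying this to $P$ and to its dual, we obtain:

\begin{corollary}\label{middle}
For $\lfloor d/2\rfloor-1\le k\le\lceil d/2\rceil$, the ratio $f(P)/f_k(P)$ is bounded in terms of~$d$.\qed
\end{corollary}

\section{Wheels in Four-Dimensional Space}

\noindent A {\it wheel\/} in a simplicial complex is a subcomplex that is a cone over a cycle. We call the apex its {\it hub\/} and the cycle its {\it rim}. One vertex of the rim is distinguished as the {\it base}.

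\begin{theorem}\label{wheels}
For each $L$, there is a constant $C_L$ with the following property. Let $\EE$ be a set of edges of a finite simplicial complex linearly embedded in~$\RR^4$. Let $\ZZ$ be a family of wheels, each of whose rims consists of at most $L$ edges, all from~$\EE$. Assume:
\begin{enumerate}
\item[(W)] If two distinct wheels of $\ZZ$ have the same base and a further common vertex, then they share exactly one rim edge at the base.
\end{enumerate}
Then $|\ZZ|\le C_L|\EE|$.
\end{theorem}

For subdivided triangles, this says that a $2$-complex in $\RR^4$ has linearly many triangles in its number of edges. That case is due to Adiprasito \cite{Ad}, with a much better constant. For longer rims, some condition like (W) is necessary: the suspension of the graph $K_{n,n}$ embeds in $\RR^4$ and consists of $n^2$ quadrilaterals on $4n$ edges.

\subsection*{2.A Two Lemmas in Characteristic Two}

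We attach an indeterminate $x_u$ to each vertex $u$ and work over the field of rational functions in these indeterminates over~$\FF_2$. The entrywise product of matrices is denoted by~$\circ$. If each index $z$ carries a label $u(z)$, we call the matrix $(x_{u(z)}+x_{u(z')})_{z,z'}$ the {\it mask\/} of the labelling. Entrywise multiplication by any matrix of the form $(y_z+y_{z'})_{z,z'}$ at most doubles the rank. For masks, there is a partial converse.

\begin{lemma}\label{unmask}
Let $\mu$ be the mask of a labelling, and let $N$ be a matrix not involving the indeterminates of its labels. There is a matrix~$D$, supported on the pairs of indices with equal labels, such that
$$
\rank(N-D)\le 2\rank(N\circ\mu).
$$
\end{lemma}

\begin{proof}
Let $E_u$ be the coordinate projection onto the indices with label~$u$, so that $N\circ\mu=\sum_u x_u(E_uN+NE_u)$. Let $\omega$ and $\omega'$ lie in the left and in the right kernel of this matrix, respectively. Differentiating the equation $\omega^{\top}(N\circ\mu)\,\omega'=0$ with respect to $x_u$ gives
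$$
\omega^{\top}E_uN\omega'=\omega^{\top}NE_u\,\omega' .
$$
This common value thus depends only on $E_u\omega$ and $E_u\omega'$. It can therefore be written as $\omega^\top E_uD_uE_u\omega'$ with a fixed matrix~$D_u$. For $D:=\sum_uE_uD_uE_u$, the bilinear form $N-D$ vanishes on the product of the two kernels, and the estimate follows.
\end{proof}

The second lemma is an instance of the anisotropy in characteristic two discovered by Papadakis and Petrotou \cite{PaPe}, and we use their method of differentiation. The linear conditions in its proof are of the type occurring in bipartite rigidity \cite{KNN}.

\begin{lemma}\label{aniso}
Consider a generic plane drawing of a simple bipartite graph with vertex classes $U$ and $W$ and with $e$ edges. Let $I$ be a matrix over~$\FF_2$, indexed by the edges. Assume that for disjoint edges $z,z'$, the sum $I(z,z')+I(z',z)$ is the parity of their number of crossings. Put
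$$
m(uw,u'w'):=(x_u+x_{u'})(x_w+x_{w'}).
$$
Then $\rank(I\circ m)\ge e-2|U|-2|W|$.
\end{lemma}

\begin{proof}
Consider weights $\omega_{uw}$ on the edges, taken to be zero on non-edges, that satisfy
\begin{equation}\label{stress}
\sum_w\omega_{uw}=\sum_w\omega_{uw}x_w=0,\qquad \sum_u\omega_{uw}=\sum_u\omega_{uw}x_u=0
\end{equation}
for all $u$ and all $w$, respectively. They form a space of dimension at least $e-2|U|-2|W|$. It suffices to show that $q:=\omega^\top(I\circ m)\,\omega$ is non-zero for each non-zero $\omega$ in that space.

Since $m$ vanishes on pairs of edges with a common vertex, $q$ is the sum of $\omega_z\omega_{z'}m(z,z')$ over the unordered pairs of disjoint edges that cross an odd number of times. By van Kampen's lemma \cite{vK,Tu}, the parities in two drawings differ by a sequence of switches. A switch is given by an edge $z$ and a vertex $y\notin z$; it changes the parities of the pairs $\{z,z'\}$ with $y\in z'$. It changes $q$ by $\omega_z\sum_{z'\ni y}\omega_{z'}m(z,z')$, which is zero by~\eqref{stress}. We may therefore order $U$ and $W$ along two parallel lines and draw straight edges. This gives
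$$
q=\sum_{u<u',\;w>w'}\omega_{uw}\,\omega_{u'w'}\,m(uw,u'w').
$$

We differentiate with respect to $x_y$ for some $y\in U$. For fixed $uw$, the array of the terms $\omega_{u'w'}m(uw,u'w')$ has vanishing row and column sums, and it vanishes for $u'=u$ and for $w'=w$. Its sums over the quadrants $\{u'>u,\,w'<w\}$ and $\{u'<u,\,w'>w\}$ are thus equal. Hence the derivatives of the weights contribute nothing, and
$$
\frac{\partial q}{\partial x_y}=\sum_w\omega_{yw}\Bigl(\sum_{u'>y,\,w'<w}+\sum_{u'<y,\,w'>w}\Bigr)\omega_{u'w'}(x_w+x_{w'}).
$$
By \eqref{stress}, we may replace $w'>w$ with $w'<w$ in the second inner sum, and then replace the range $u'\ne y$ with $u'=y$. We obtain
$$
\frac{\partial q}{\partial x_y}=\sum_{w'<w}\omega_{yw}\,\omega_{yw'}(x_w+x_{w'})=\sum_w x_w\,\omega_{yw}^2 .
$$
So $\partial^2q/\partial x_w\partial x_y=\omega_{yw}^2$ for every edge $yw$, and $q=0$ implies $\omega=0$.
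\end{proof}

\subsection*{2.B The Intersection Matrix of a Family of Wheels}

\begin{proof}[Proof of Theorem \ref{wheels}]
We may assume that all rims have the same length $\ell+1$. For a wheel~$z$, let $u_0(z)$ be its hub, and let $v(z),u_1(z),\dots,u_\ell(z)$ be its rim in cyclic order, starting at the base. Colour the vertices at random with $\ell+2$ colours, one for each of these roles, and keep the correctly coloured wheels. At the cost of a factor $(\ell+2)^{\ell+2}$, we may thus assume that each vertex occurs in only one role. Let $\mu_i$ be the mask of the labelling~$u_i$, and put $\mu:=\mu_0\circ\dots\circ\mu_\ell$.

Choose a short generic vector $\tau\in\RR^4$, and let $I(z,z')\in\FF_2$ be the intersection number of the $2$-chains $z$ and $z'+\tau$. The combinations of wheels that are cycles form a subspace of $\FF_2^{\ZZ}$ of codimension at most~$|\EE|$. Two cycles in $\RR^4$ have intersection number zero, so $\rank I\le2|\EE|$.

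If $\mu(z,z')\ne0$ and $v(z)\ne v(z')$, the two wheels are disjoint, and $I(z,z')=0$. Hence $I\circ\mu$ is block diagonal with respect to the sets $\ZZ_v$ of wheels with base~$v$. Writing $I_v$ for the restriction of $I$ to~$\ZZ_v$, we get
\begin{equation}\label{global}
\sum_v\rank(I_v\circ\mu)\le 2^{\ell+2}|\EE| .
\end{equation}

We now fix $v$ and remove all masks other than $m:=\mu_1\circ\mu_\ell$. Let $m^{(s)}$ be the entrywise $2^s$-th power of~$m$. In characteristic two, entrywise multiplication by $m^{(s)}$ increases the rank by a factor of at most four. Let $i\notin\{1,\ell\}$, and let $N$ be the entrywise product of $I_v\circ m^{(s)}$ with some masks other than~$\mu_i$. Lemma~\ref{unmask}, applied to $N$ and~$\mu_i$, yields a matrix~$D$. Condition (W) gives $D\circ m^{(s)}=0$, so
$$
\rank(N\circ m^{(s)})\le 4\rank(N-D)\le 8\rank(N\circ\mu_i).
$$
This step removes $\mu_i$ and replaces $m^{(s)}$ with $m^{(s+1)}$. The Frobenius homomorphism preserves ranks and fixes~$I_v$. After $\ell-1$ steps, we therefore have
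\begin{equation}\label{local}
\rank(I_v\circ m)\le 8^{\ell-1}\rank(I_v\circ\mu).
\end{equation}

By (W), the pairs $u_1(z)u_\ell(z)$ for $z\in\ZZ_v$ are distinct. They are the edges of a bipartite graph with at most $\deg_\EE v$ vertices. Take $v$ as origin and project along $\tau$ to~$\RR^3$. The two triangles of $z$ at $v$ then define a path on the unit sphere, and these paths form a drawing of the graph.

Suppose that $z$ and $z'$ give disjoint edges. By (W), the wheels meet only in~$v$. Let $C$ and $C'$ be the cones spanned by a triangle of $z$ at $v$ and by a triangle of $z'$ at~$v$. This pair of triangles contributes to $I(z,z')$ exactly if $\tau\in C-C'$, and to $I(z',z)$ exactly if $-\tau\in C-C'$. Since $C\cap C'=\{0\}$, the projections of $C$ and $C'$ cross exactly if one of these two exclusive conditions holds. Thus $I(z,z')+I(z',z)$ is the crossing parity of the two paths. After a small perturbation and a stereographic projection, Lemma~\ref{aniso} gives
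$$
|\ZZ_v|\le 2\deg_\EE v+\rank(I_v\circ m).
$$
Summing over $v$ and using \eqref{global} and \eqref{local} proves the theorem.
\end{proof}

\section{Large Faces and Crowded Faces}

\noindent If $(*)$ fails in dimension~$d$, there is a sequence of $d$-polytopes $P=P_n$ with $f(P)=o(\ph(P))$. We call such a sequence {\it exceptional}. We suppress the index $n$ and write $\ph:=\ph(P)$.

\begin{lemma}\label{threshold}
After passing to a subsequence of an exceptional sequence, there are integers $t=t_n\ge2$ with $t\to\infty$ and $t^2f(P)=o(\ph)$ that have the following property. For each $\varepsilon>0$, there is a constant $M$ such that, for all large~$n$,
$$
\sum_{M<a(J)\le t}a(J)b(J)\le\varepsilon\ph\qquad\text{and}\qquad\sum_{M<b(J)\le t}a(J)b(J)\le\varepsilon\ph .
$$
\end{lemma}

\begin{proof}
The numbers $\beta_n(M):=\ph^{-1}\sum_{b(J)\le M}a(J)b(J)$ lie in $[0,r+1]$. By a diagonal argument, we may assume that they converge for every integer~$M$. Their limits increase with $M$ to some number~$\beta$. If $t_n$ tends to infinity slowly enough, then $\beta_n(t_n)\to\beta$ and $t_n^2f(P)=o(\ph)$. The same reasoning applies to~$a$.
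\end{proof}

\begin{definition}
A face $J$ is {\it large\/} if $a(J)>t$, and {\it crowded\/} if $b(J)>t$. These terms always refer to~$P$, also when $J$ is viewed as a face of an interval.
\end{definition}

Faces of crowded faces are crowded, and faces containing large faces are large. Since $t\ge2$, no edge of $P$ is large and no ridge is crowded. Passing to the dual polytopes interchanges the two notions and preserves all our assumptions.

The sum of $a(J)$ over the crowded faces is at most $(r+1)\ph/t$, and dually. At most $t^2f(P)$ flags contain a face that is neither large nor crowded. Hence there are only $o(\ph)$ chains of each of the following kinds:
\begin{enumerate}
\item[(C)] chains whose greatest element is crowded;
\item[(L)] chains whose least element is large;
\item[(N)] chains containing a face that is neither large nor crowded.
\end{enumerate}
We first treat dimension five, which is needed for dimension seven.

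\begin{proposition}\label{five}
There is a constant $c$ such that $\ph(Q)\le c\,f_2(Q)$ for all $5$-polytopes~$Q$.
\end{proposition}

\begin{proof}
By Corollary~\ref{middle}, it suffices to exclude an exceptional sequence with $d=5$. Consider the pairs $(v,R)$ of a $3$-face $R$ and one of its vertices. Each $R$ lies in two facets and has $4f_1(R)\le12f_0(R)$ flags, so there are at least $\ph/24$ pairs. All but $o(\ph)$ of them have the following properties.
\begin{enumerate}
\item[i)] Every $2$-face in $[v,R]$ is large or crowded. This follows from~(N).
\item[ii)] At most one $2$-face in $[v,R]$ is large. This follows from (L) and Lemma~\ref{planar}, applied to the dual of~$R$.
\item[iii)] No edge $E\in[v,R]$ lies in two crowded $2$-faces of~$R$. This follows from (C) and Lemma~\ref{planar}, applied to~$P/E$.
\end{enumerate}
By i) and ii), all sides of the polygon $R/v$ but at most one are crowded. Two crowded sides are then adjacent, contrary to~iii).
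\end{proof}

From now until the end of section~6, we consider an exceptional sequence with $d=7$. For $2\le i\le6$, let $n_i$ be the number of chains $v\subset J\subset H$ in which $v$ is a vertex, $J$ has rank~$i$, and $H$ is a facet.

\begin{mntheorem}\label{main}
For $2\le d\le7$ and $\lfloor d/2\rfloor-1\le k\le\lceil d/2\rceil$, the ratio $\ph(P)/f_k(P)$ is bounded on the class of $d$-polytopes.
\end{mntheorem}

\begin{proof}
By Corollary~\ref{middle}, we have to prove~$(*)$. Forming a pyramid doubles $f$ and does not decrease~$\ph$, so we may assume $d=7$. Proposition~\ref{five}, applied to the $5$-polytopes $H/v$, yields
$$
\ph=\sum_{v\subset H}\ph(v,H)\le c\sum_{v\subset H}f_2(H/v)=c\,n_4 .
$$
For an exceptional sequence, we show in Proposition~\ref{ends} that $n_2$ and $n_6$ are $o(\ph)$. In Proposition~\ref{centre}, we deduce $n_4=o(\ph)$. This is a contradiction.
\end{proof}

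\section{The Block Graph of an Interval}

\noindent Throughout this section, $E$ denotes an edge of~$P$, so $P/E$ is a $5$-polytope. Its crowded faces have dimension at most two. Let $K$ be a proper face of $P$ containing~$E$.

\begin{definition}
A {\it hole\/} of length $\ell\ge3$ in $K/E$ is a cyclic sequence of distinct vertices $x_1,\dots,x_\ell$ of $K/E$ with two properties: for $i\ne j$, the face $x_i\vee x_j$ is crowded if and only if $x_i$ and $x_j$ are consecutive; and $x_1\vee\dots\vee x_\ell$ is not crowded.

We denote by $S_L(E,K)$ the set of those vertices of $K/E$ that lie on a hole of length at most~$L$, or on an edge common to two crowded polygons of~$K/E$.
\end{definition}

Note that no crowded face contains three vertices of a hole.

\begin{proposition}\label{holes}
For each fixed~$L$, we have $\sum_{E,K}|S_L(E,K)|=o(\ph)$.
\end{proposition}

\begin{proof}
Let $F$ be an edge of $K/E$ lying in two crowded polygons of $K/E$. Then $K$ is an edge or a facet of the $3$-polytope $P/F$ that contains two crowded vertices. By Lemma~\ref{planar} and~(C), such edges contribute $o(\ph)$ to the sum.

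Now consider the triples $(E,x,K)$ such that $x$ lies on a hole of length at most $L$ in $K/E$. For each triple, choose such a hole $x=x_1,x_2,\dots,x_\ell$. The faces $G_i:=x_i\vee x_{i+1}$, with indices modulo~$\ell$, are crowded and distinct, and $K$ is not crowded. We thus obtain a wheel $z$ in the barycentric subdivision of $\partial(P/E)$, with hub~$K$, base~$x$, and rim
$$
x_1,\;G_1,\;x_2,\;G_2,\;\dots,\;x_\ell,\;G_\ell .
$$
Let $\JJ(z)$ consist of the face $G_1\vee G_\ell$ and the faces $x\vee Y$, where $Y$ runs through the vertices of this rim other than $x_\ell,G_\ell,x,G_1,x_2$. These are at most $2L$ faces between $x$ and~$K$. None is crowded, since each contains three vertices of the hole or two non-consecutive ones.

Given $\varepsilon>0$, choose $M$ as in Lemma~\ref{threshold}. We discard the triples for which some $J\in\JJ(z)$ has $b(J)>M$. Counting the chains $E\subset x\subset J\subseteq K$, we see that at most $9\varepsilon\ph$ triples are discarded.

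Among the remaining triples, draw an arrow from $(E,x,K)$ to $(E,x,K')$ if $K'\ne K$ and $K'$ contains a member of $\JJ(z)$. A face with $b(J)\le M$ lies in at most $9M$ faces, so each out-degree is at most $18LM$. We can therefore keep a proportion $1/(36LM+1)$ of these triples in such a way that no arrow joins two of them.

For fixed~$E$, the wheels kept satisfy~(W). Indeed, let two of them, $z$ and~$z'$, have the base $x$ and a further common vertex~$Y$. As there is no arrow, neither hub contains the other as a face, so $Y$ lies on both rims. Since $x\vee Y\subset K'$, we have $x\vee Y\notin\JJ(z)$. Hence $x\vee Y$ is $G_1$ or~$G_\ell$. By symmetry, it is also a neighbour of $x$ on the rim of~$z'$. The wheels thus share a rim edge at~$x$. They do not share both, because $G_1\vee G_\ell\not\subset K'$.

Every rim edge corresponds to a chain $E\subset x_i\subset G$ with $G$ crowded. By (C) and Theorem~\ref{wheels}, summed over~$E$, we have kept $o(\ph)$ triples. The total number of triples is therefore at most $9\varepsilon\ph+o(\ph)$, and $\varepsilon$ was arbitrary.
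\end{proof}

\begin{definition}
A {\it block\/} of $K/E$ is a maximal crowded face of $K/E$ of positive dimension; it is an edge or a polygon. The {\it block graph\/} $T(E,K)$ is the bipartite incidence graph of the vertices and the blocks of~$K/E$.
\end{definition}

\begin{lemma}\label{ear}
Every cycle of length at most $2L$ in $T(E,K)$ contains a block whose two neighbours on the cycle both lie in $S_L(E,K)$.
\end{lemma}

\begin{proof}
If two distinct blocks share two vertices, then they are polygons with a common edge, and both vertices lie in $S_L(E,K)$. This settles cycles of length four.

Otherwise, let $x_1,\dots,x_\ell$ be the vertices of $K/E$ on the cycle, in order, where $3\le\ell\le L$. Choose indices with $j-i\ge2$ minimal such that $x_i\vee x_j$ is crowded; the pair $(1,\ell)$ is a candidate. If $x_i,\dots,x_j$ is a hole, we are done. If not, then $j=i+2$, and $x_i\vee x_{i+1}\vee x_{i+2}$ is a crowded polygon, hence a block. It differs from one of the two blocks next to $x_{i+1}$ on the cycle, and our first observation applies.
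\end{proof}

For facets, planarity now shows that the block graphs have, on average, no more edges than forests. We write $|Z\cap W|$ for the number of vertices of a block $Z$ that lie in a set~$W$.

\begin{proposition}\label{forest}
For each edge $E$ and each facet $H\supset E$ of~$P$, let $W=W(E,H)$ be any set of vertices of $H/E$. Then
$$
\sum_{E,H}\;\sum_Z\bigl(|Z\cap W|-1\bigr)\;\le\;\sum_{E,H}|W|+o(\ph),
$$
where $Z$ runs through the blocks of $H/E$ that meet~$W$.
\end{proposition}

\begin{proof}
Fix~$L$, and apply Lemma~\ref{shadow} to each $P/E$. From $T(E,H)$, we delete the edges at blocks not in~$\Sigma_H$. For given~$E$, a crowded face is affected for at most two facets. By~(C), we thus delete $o(\ph)$ edges in total. The remaining graphs are planar.

Next we delete the edges $(x,Z)$ for which $x$ and another vertex of $Z$ lie in $S_L(E,H)$. By Lemma~\ref{planar}, applied to $\Sigma_H$, and by Proposition~\ref{holes}, these are again $o(\ph)$ edges. By Lemma~\ref{ear}, all cycles that are left have length at least $2L+2$.

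By Euler's formula, a planar graph with $\nu$ nodes and girth at least $2L+2$ has at most $\nu+\nu/L$ edges. We apply this to the subgraph induced by $W$ and the blocks meeting~$W$. The numbers $\nu$ add up to at most~$3\ph$. The asserted inequality thus holds with an additional term $3\ph/L$, and $L$ was arbitrary.
\end{proof}

We also need these results for the dual polytopes. For a ridge $R$ of $P$ and a non-empty face $K\subset R$, the {\it dual blocks\/} of $[K,R]$ are its minimal large elements of rank at most four. They have rank three or four. The {\it dual block graph\/} $T^*(K,R)$ joins each dual block to the elements of rank five in $[K,R]$ that contain it.

\section{Intervals between Edges and Facets}

\noindent We now prove the first of the two statements used for the Main Theorem.

\begin{proposition}\label{ends}
We have $n_2=o(\ph)$ and $n_6=o(\ph)$.
\end{proposition}

\begin{proof}
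By duality, it suffices to treat~$n_2$, which is twice the number of pairs $E\subset H$ of an edge and a facet. Suppose that, along a subsequence, there are at least $\delta\ph$ such pairs, where $\delta>0$. Fix an integer $L\ge1/\delta$. Since $\sum\ph(E,H)=\ph/2$, at least half of the pairs satisfy $\ph(E,H)\le L$. For these, $[E,H]$ has at most $L$ elements of each rank.

We apply (N), Proposition~\ref{holes}, Lemma~\ref{ear}, and the duals of the last two, recalling that a ridge lies in only two facets. For large~$n$, we find a pair whose $4$-polytope $\Lambda:=H/E$ has the following properties:
\begin{enumerate}
\item[i)] every face of $\Lambda$ is large or crowded;
\item[ii)] the graph $T(E,H)$ is a forest;
\item[iii)] for each facet $R$ of~$\Lambda$, the graph $T^*(E,R)$ is a forest.
\end{enumerate}
For the rest of the proof, vertices, edges, polygons, and facets are those of~$\Lambda$. The dual blocks in iii) are the large vertices of~$R$, and the large edges of $R$ without a large end. They are joined to the polygons of $R$ containing them. In particular, {\it no two large vertices are adjacent}, since they would lie in two common polygons of a facet.

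Let $\Gamma$ be the graph of those vertices and edges that are not large. We claim that $\Gamma\cap R$ is connected for each facet~$R$. Let $\chi$ be an $\FF_2$-valued function on its vertices that is constant on components. To an edge $(G,Y)$ of $T^*(E,R)$, with $G$ a polygon and $Y$ a dual block, assign the weight $\chi(x)+\chi(x')$. Here $x,x'$ are the ends of $Y$ if $Y$ is an edge, and the neighbours of $Y$ in $G$ if $Y$ is a vertex.

Going around~$G$, we see that the weights at $G$ add up to zero. The same holds at a vertex~$Y$, by going through its neighbours in cyclic order. At an edge~$Y$, the two weights are equal. The weights thus form a cycle modulo two in a forest, so they all vanish. Hence $\chi$ agrees on the ends of each edge of $R$ without a large end, and on all neighbours in $R$ of each large vertex. As the graph of $R$ is connected, $\chi$ is constant. This proves the claim.

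Let $y$ be any vertex. The facets missing $y$ cover all other vertices. They are connected through polygons, and each polygon contains a vertex of~$\Gamma$. By the claim, any two vertices $x,x'\ne y$ of $\Gamma$ are therefore joined by a path in $\Gamma$ that avoids~$y$. By~i), each edge of $\Gamma$ lies in a block, so this path gives a walk in $T(E,H)$ avoiding~$y$. Since $y$ was arbitrary, the unique path from $x$ to $x'$ in the forest $T(E,H)$ has length two.

Any two vertices of $\Gamma$ thus lie in a common block. In a forest, this forces all of them to lie in a single block~$Z$. As $\dim Z\le2$, at least two vertices of $\Lambda$ lie outside~$Z$. The vertices outside $Z$ are large and induce a connected graph. So two large vertices are adjacent, which is a contradiction.
\end{proof}

\section{Counting Chains of Middle Rank}

\noindent The second statement follows by comparing Proposition~\ref{forest} with Euler's formula. In this section, $v,E,X,F,G,R,H$ denote faces of ranks $1,\dots,7$, in this order. An expression such as $\#(v,F,H)$ denotes the number of chains of the indicated form.

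\begin{proposition}\label{centre}
We have $n_4=o(\ph)$.
\end{proposition}

\begin{proof}
Summing Euler's formula over the $5$-polytopes $H/v$ gives
$$
n_2-n_3+n_4-n_5+n_6=2\,\#(v,H)\le 2n_2 .
$$
By Proposition~\ref{ends}, we thus have
\begin{equation}\label{euler}
n_4=n_3+n_5+o(\ph).
\end{equation}
Let $l_3$ be the number of chains $(v,X,H)$ with $X$ large, and $l_4$ the number of chains $(v,F,H)$ with $F$ large.

We first apply Proposition~\ref{forest}, taking for $W$ the vertices of $H/E$ that are not large. An edge of $H/E$ that is crowded but not large lies in a block and has both ends in~$W$. A block with $k\ge1$ vertices in $W$ contains at most $\frac32(k-1)$ edges with both ends in~$W$. Together with (N), this gives
$$
\#(E,F,H: F\text{ not large})\le\tfrac32\,\#(E,X,H: X\text{ not large})+o(\ph).
$$
We double both sides by adjoining a vertex $v\subset E$. There are at least three edges between $v$ and~$F$, and exactly two between $v$ and~$X$. Hence
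\begin{equation}\label{upper}
n_4-l_4\le n_3-l_3+o(\ph).
\end{equation}

Next we apply the dual of Proposition~\ref{forest} to the intervals $[v,R]$, taking for $W$ all elements of rank five. We double both sides by adjoining a facet $H\supset R$. The right-hand side becomes
$$
\#(v,G,R,H)+o(\ph)=2n_5+o(\ph).
$$
On the left-hand side, there are two kinds of dual blocks.

Let $l_4'$ count the chains $(v,F,H)$ in which $F$ is large but no $X$ between $v$ and $F$ is large. Such an $F$ is a dual block of $[v,R]$ for each $R$ between $F$ and~$H$. There are at least three such~$R$, and each contributes~$1$.

For a chain $(v,X,H)$ with $X$ large, let $\alpha_0,\alpha_1,\alpha_2$ be the face numbers of the $3$-polytope $H/X$. Each of its polygons $R$ contributes its number of sides less one. The total is $2\alpha_1-\alpha_2=2\alpha_0+\alpha_2-4$. With sums extending over these $l_3$ chains, we obtain
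$$
3l_4'+\sum(2\alpha_0+\alpha_2-4)\le 2n_5+o(\ph).
$$
Since $l_4\le l_4'+\sum\alpha_0$, it follows that
\begin{equation}\label{lower}
2l_4+l_4'+\sum(\alpha_2-4)\le 2n_5+o(\ph).
\end{equation}

Adding twice \eqref{upper} to \eqref{lower} and using \eqref{euler}, we find
$$
l_4'+\sum(\alpha_2-2)=o(\ph).
$$
Every $3$-polytope satisfies $\alpha_0\le2(\alpha_2-2)$, so $l_4=o(\ph)$. By duality, there are also only $o(\ph)$ chains $(v,F,H)$ with $F$ crowded. By~(N), we conclude that $n_4=o(\ph)$.
\end{proof}

This completes the proof of the Main Theorem.

\section{Some Results on Unavoidable Faces}

\noindent The upper end of the range in the Main Theorem extends the qualitative content of Nikulin's theorem to arbitrary polytopes of dimension at most seven. We state the case of four-dimensional faces.

\begin{corollary}\label{list}
The average number of flags of a $4$-face of a $7$-polytope is bounded by an absolute constant. Consequently, there is a finite list of $4$-polytopes such that every polytope of dimension at least seven has a face combinatorially equivalent to one of them.
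\end{corollary}

\begin{proof}
For a $7$-polytope, we have $\sum_{\dim J=4}a(J)\le\ph(P)\le c\,f_4(P)$. Some $4$-face thus has at most $c$ flags, hence at most $c$ vertices. A polytope of higher dimension has a face of dimension seven.
\end{proof}

\begin{example}
The cyclic $d$-polytope with $n$ vertices has at most $n^{k+1}$ faces of dimension~$k$, whereas its number of flags has order $n^{\lfloor d/2\rfloor}$. These polytopes and their duals show that the Main Theorem fails for every $k$ outside the stated range. For $d=6$, each edge of the cyclic polytope lies in $n-2$ triangles. Every $4$-face of its dual thus has $n-2$ facets, so seven cannot be replaced with six in Corollary~\ref{list}.
\end{example}

\begin{remark}
The restriction on the dimension is essential for our proof of Proposition~\ref{forest}. Theorem~\ref{wheels} controls only cycles of bounded length, and we passed to all cycles by using the planarity of the complexes~$\Sigma_H$. In higher dimensions, one meets $2$-cycles in four-dimensional shadow boundaries, and we know no corresponding reduction to cycles of bounded size.
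\end{remark}

\end{document}
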